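# Non-amenability of the Hanoi Towers groups and of contracting groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hanoi Towers group on $k\ge4$ pegs is not amenable and has no non-abelian free subgroup. This answers two questions of Grigorchuk and Šuniḱ. We also construct non-amenable contracting self-similar groups, answering a question of Nekrashevych. They can be taken to be 2-groups, or to have conformal dimension arbitrarily close to 2, so the threshold in the amenability theorem of Matte Bon, Nekrashevych and Zheng is optimal. In every case non-amenability follows from one criterion, whose analytic hypothesis is an inequality on the first level of the tree.

## 1. Introduction

The Hanoi Towers group $H^{(k)}$ acts on words over $X=\{0,\dots,k-1\}$. It is generated by the involutions $a_{ij}=a_{ji}$, $i\ne j$, defined by
$$a_{ij}(iw)=jw,\qquad a_{ij}(jw)=iw,\qquad a_{ij}(xw)=x\,a_{ij}(w)\quad(x\ne i,j).$$
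A word lists the pegs occupied by the disks, smallest disk first, and $a_{ij}$ makes the legal move between pegs $i$ and $j$. Grigorchuk and Šuniḱ [GS] introduced these groups. They noted that $H^{(3)}$ is amenable, and asked whether $H^{(k)}$, $k\ge4$, is amenable and whether it contains a free group of rank two.

**Previous results.** Amenability is known for the Basilica group (Bartholdi–Virág [BV]) and for groups of bounded automata (Bartholdi–Kaimanovich–Nekrashevych [BKN]). It is also known for automata of linear and quadratic activity (Amir–Angel–Virág [AAV1, AAV2], Juschenko–Nekrashevych–de la Salle [JNS]). Matte Bon, Nekrashevych and Zheng [MNZ] proved that a finitely generated contracting group is amenable if its limit space has Ahlfors-regular conformal dimension less than 2. None of these results covers $H^{(4)}$, which has exponential activity and is not contracting.

Nekrashevych [N1] proved that contracting groups have no non-abelian free subgroups, and asked whether they are all amenable. Non-amenable groups without free subgroups exist by Ol'shanskii [Ol], and residually finite torsion examples are due to Ershov [Er]. To my knowledge, no example generated by a finite automaton was known.

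**New results.**

**Theorem A.** *For every $k\ge4$, the group $H^{(k)}$ is not amenable and contains no non-abelian free subgroup.*

**Theorem B.**

1. *Let $A=\mathrm{Alt}(6)$ act on words over six letters by permuting the first letter. For $a\in A$ define $b(a)=(b(a),b(a),a,a,a,1)$. The group generated by $A$ and all the $b(a)$ is contracting and not amenable.*
2. *For every $\varepsilon>0$ there is a non-amenable contracting automaton group whose limit space has Ahlfors-regular conformal dimension less than $2+\varepsilon$.*
3. *There is a non-amenable contracting automaton group in which the order of every element is a power of 2.*

**Method.** An infinite amenable automaton group has an isometric action on a Hilbert space in which lifts of the generators to arbitrarily deep vertices move every point by a definite amount (§3). Branching forces the vertices of one level to act, in effect, on orthogonal subspaces that share a fixed amount of energy. An energy inequality then shows that each share tends to zero (§4), a contradiction.

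Two ingredients are borrowed. Rescaling almost invariant vectors to obtain an affine action goes back to Mok, Korevaar–Schoen and Shalom; see [KS, Sh]. The treatment of commuting subgroups in §4 follows the idea of Shalom's splitting theorem [Sh]. The energy inequality can be viewed as the reverse of the contraction used to prove amenability in [BV, BKN].

## 2. The criterion

Let $X$ be a finite alphabet with at least two letters. Automorphisms of the tree $X^*$ act on the left. The *section* $g|_v$ is defined by $g(vw)=g(v)\,g|_v(w)$, so that
$$(gh)|_v=g|_{h(v)}\,h|_v .$$
If $g$ fixes every letter, we write $g=(g|_x)_{x\in X}$ and call $\{x:g|_x\neq1\}$ its *support*. We write $v*g$ for the automorphism that sends $vw$ to $v\,g(w)$ and fixes all words outside $vX^*$. We use $[g,h]=ghg^{-1}h^{-1}$. For a group $L$ of automorphisms, put $L'=[L,L]$ and
$$L_{[v]}=\{g|_v: g\in L,\ g(v)=v\}.$$

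An *automaton group* is a group $G$ of automorphisms with a finite symmetric generating set $S$ such that $s|_x\in S\cup\{1\}$ for all $s\in S$, $x\in X$. Its word length $\ell$ satisfies
$$\ell(g|_v)\le \ell(g).\tag{1}$$
It is *contracting* if there is a finite set containing all sufficiently deep sections of each element. The smallest such set is the *nucleus*.

The group is *self-replicating* if it is transitive on $X$ and $G_{[x]}=G$ for some letter $x$. In that case induction on length gives, for all words $v,w$ of equal length and all $h\in G$, an element $g\in G$ with $g(v)=w$ and $g|_v=h$. A self-replicating group is infinite, because a proper subgroup maps onto it.

A *Hilbert $G$-space* is a real Hilbert space $Y$ on which $G$ acts by affine isometries. Put
$$\mathcal E(y)=\sum_{s\in S}\|sy-y\|^2,\qquad E(Y)=\inf_{y\in Y}\mathcal E(y).$$
The orthogonal sum $Y^{X^n}$, with $\|y\|^2=\sum_w\|y_w\|^2$, is a Hilbert $G$-space under
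$$(gy)_{g(w)}=g|_w\,y_w .\tag{2}$$
Separating the first letter identifies $Y^{X^n}$ with $(Y^{X^{n-1}})^X$.

**Theorem C.** *Let $G$ be a self-replicating automaton group with the following properties.*

* **(a)** *There is a normal subgroup $K$ such that $x*K\le K$ for all $x\in X$, and such that $K_{[u]}$ has finite index in $G$ for some word $u$, possibly empty.*
* **(b)** *There is $\Lambda>1$ such that $E(Y^X)\ge\Lambda E(Y)$ for every Hilbert $G$-space $Y$.*

*Then $G$ is not amenable.*

Every regular branch group satisfies (a), with $u$ empty.

## 3. A consequence of amenability

**Proposition 1.** *Let $G$ be an infinite amenable automaton group. There is a Hilbert $G$-space $Z$ with the following property. If $h_1,\dots,h_m$ generate a subgroup of finite index in $G$, then there is $\kappa>0$ such that*
$$\max_i\|g_iz-z\|\ge\kappa$$
*for all $z\in Z$, all $v\in X^*$, and all $g_1,\dots,g_m\in G$ with $g_i(v)=v$ and $g_i|_v=h_i$.*

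*Proof.* **Step 1: choice of scales.** Let $G$ act on real $\ell^2(G)$ by left translation, and let $B(r)$ be the ball of radius $r$ in $G$. Define
$$\delta(r)=\min\Big\{\max_{s\in S}\|s\xi-\xi\| :\ \|\xi\|=1,\ \operatorname{supp}\xi\subseteq B(r)\Big\}.$$
This function is non-increasing, and it tends to 0 by amenability. An element of length $2r+1$ moves $B(r)$ to a disjoint set, so $\delta(r)\ge\sqrt2/(2r+1)$.

Hence for every $j\geq1$ there is $r_j\ge j$ with
$$\delta(r_j+j)\ge\tfrac12\,\delta(r_j).\tag{3}$$
Otherwise $\delta(nj)$ would decay exponentially in $n$. Put $\delta_j=\delta(r_j)$ and let $\xi_j$ be a minimizer.

**Step 2: the space $Z$.** The vectors $c_j(g)=(g\xi_j-\xi_j)/\delta_j$ satisfy $\|c_j(g)\|\le\ell(g)$. Restrict $j$ to a subsequence along which $\langle c_j(g),c_j(h)\rangle$ converges for all $g,h$. The limit kernel is positive semidefinite. It therefore equals $\langle c(g),c(h)\rangle$ for vectors $c(g)$ spanning a dense subspace of a Hilbert space $Z$.

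Since $c(1)=0$, the finite sums
$$z=\sum_g t_g\,c(g),\qquad \sum_g t_g=1,\tag{4}$$
are dense in $Z$. We have $\|c(fg)-c(fh)\|=\|c(g)-c(h)\|$ for all $f,g,h$, because this holds for each $c_j$. So $f\cdot c(g)=c(fg)$ extends to an action by affine isometries.

It suffices to prove the inequality for $z$ of the form (4). Put
$$\eta_j=\sum_g t_g\,g\xi_j=\xi_j+\delta_j\sum_g t_g\,c_j(g).$$
Then
$$\|\eta_j\|\to1,\qquad \|f\eta_j-\eta_j\|/\delta_j\to\|fz-z\|\quad\text{for all }f\in G.\tag{5}$$

**Step 3: passing to sections.** Define $p:G\to G$ by $p(g)=g|_{g^{-1}(v)}$. Then $p(g_ig)=h_i\,p(g)$, and $\ell(p(g))\le\ell(g)$ by (1). For $\eta\in\ell^2(G)$ put
$$(M\eta)(h)=\Big(\sum_{p(g)=h}\eta(g)^2\Big)^{1/2}.$$
The map $M$ preserves norms and satisfies $M(g_i\eta)=h_iM\eta$. It is 1-Lipschitz, by the triangle inequality in each fibre of $p$. So the non-negative function $\zeta_j=M\eta_j$ satisfies
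$$\|\zeta_j\|=\|\eta_j\|,\qquad \|h_i\zeta_j-\zeta_j\|\le\|g_i\eta_j-\eta_j\|.$$

Let $F$ be a set of left coset representatives of $L=\langle h_1,\dots,h_m\rangle$, and put $\theta_j=\sum_{f\in F}f\zeta_j$. Non-negativity gives $\|\theta_j\|\ge\|\zeta_j\|$. For $s\in S$ write $sf=f'l_{s,f}$, where $l_{s,f}\in L$ and $f\mapsto f'$ is a permutation of $F$. Then
$$\|s\theta_j-\theta_j\|\le\sum_{f\in F}\|l_{s,f}\zeta_j-\zeta_j\|\le C\max_i\|h_i\zeta_j-\zeta_j\|.$$
Here $C$ depends only on $F$ and $h_1,\dots,h_m$.

The function $\theta_j$ is supported in $B(r_j+R)$ for some $R$ independent of $j$. For $j\ge R$, inequality (3) therefore gives
$$\tfrac12\delta_j\|\eta_j\|\le\delta(r_j+j)\,\|\theta_j\|\le\max_{s\in S}\|s\theta_j-\theta_j\|\le C\max_i\|g_i\eta_j-\eta_j\|.$$
Divide by $\delta_j$ and apply (5). The proposition follows with $\kappa=1/(2C)$. ∎

## 4. A consequence of branching

**Proposition 2.** *Let $G$ and $K$ satisfy the hypotheses of Theorem C, and let $T\subset K'$ be finite. There is a constant $C_T$ such that, for every Hilbert $G$-space $Z$, every $n$ and every $v\in X^n$,*
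$$\inf_{z\in Z}\ \max_{t\in T}\|(v*t)z-z\|^2\le C_T\,\Lambda^{-n}E(Z).$$

*Proof.* Write the action as $gz=\pi(g)z+c(g)$, with $\pi$ an orthogonal representation. For $L\le G$, let $Z^L$ be the subspace of $\pi(L)$-invariant vectors and $P^L$ the orthogonal projection onto it.

**Step 1: orthogonal subspaces.** For $w\in X^n$ put
$$K_w=w*K,\qquad N_w=\{g\in G: g(w)=w,\ g|_w=1\}.$$
By (a), $K_w\le G$. The following facts are immediate.

* $K_w$ and $N_w$ commute, since they move disjoint sets of words.
* $K_w\le N_{w'}$ for $w'\ne w$.
* $gN_wg^{-1}=N_{g(w)}$. Since $K$ is normal, also $gK_wg^{-1}=K_{g(w)}$.

By the first fact, $P^{N_w}$ and $P^{K_w}$ commute. So $P_w=P^{N_w}(1-P^{K_w})$ is the orthogonal projection onto
$$Z_w=Z^{N_w}\cap(Z^{K_w})^\perp .$$
By the second fact, $Z_{w'}\subseteq Z^{K_w}$ for $w'\neq w$, so the spaces $Z_w$ are pairwise orthogonal. By the third, $\pi(g)P_w=P_{g(w)}\pi(g)$.

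Let $P=\sum_wP_w$ be the projection onto $U=\bigoplus_w Z_w$. The formula $y\mapsto\pi(g)y+Pc(g)$ makes $U$ a Hilbert $G$-space. The map $P:Z\to U$ is equivariant and 1-Lipschitz, so
$$E(U)\le E(Z).\tag{6}$$
In this action, $g$ carries the $w$-coordinate to the $g(w)$-coordinate by the affine isometry
$$\alpha(g,w):Z_w\to Z_{g(w)},\qquad y\mapsto\pi(g)y+P_{g(w)}c(g).$$
These maps satisfy $\alpha(gh,w)=\alpha(g,h(w))\,\alpha(h,w)$.

**Step 2: $U$ has the form $Y^{X^n}$.** For $g\in N_v$, the map $\alpha(g,v)$ is translation by $P_vc(g)$. It commutes with $\alpha(h,v)$ for all $h\in K_v$. Hence $P_vc(g)\in Z^{K_v}\cap Z_v=0$.

So the action of the stabilizer of $v$ on $Z_v$ factors through the homomorphism $g\mapsto g|_v$, which is onto $G$. We obtain a Hilbert $G$-space $Y$, with underlying space $Z_v$ and action
$$g|_v\bullet y=\alpha(g,v)y\qquad\text{when } g(v)=v.$$
For each $w\in X^n$ choose $f_w\in G$ with $f_w(v)=w$ and $f_w|_v=1$. For any $g\in G$, the element $f_{g(w)}^{-1}gf_w$ fixes $v$ and has section $g|_w$ there. Thus
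$$\alpha(g,w)\,\alpha(f_w,v)\,y=\alpha(f_{g(w)},v)\,(g|_w\bullet y).$$
Comparing with (2), the map $(y_w)\mapsto\sum_w\alpha(f_w,v)y_w$ is an equivariant isometry from $Y^{X^n}$ onto $U$. Applying (b) $n$ times and then (6), we get
$$E(Y)\le\Lambda^{-n}E(Z).\tag{7}$$

**Step 3: removing the displacement outside $Z_v$.** Fix $y\in Z_v$. For $t\in T$ put $\Delta_t=(v*t)y-y$, computed in the original action on $Z$.

The map $h\mapsto P^{K_v}(hy-y)=P^{K_v}c(h)$ is a homomorphism from $K_v$ to the additive group of $Z$. It vanishes at $v*t$, because $t\in K'$. Hence $P^{K_v}\Delta_t=0$, and
$$P^{N_v}\Delta_t=P_v\Delta_t=t\bullet y-y.\tag{8}$$

Let $z=\sum_g\lambda_g\,gy$ be a finite convex combination with all $g\in N_v$. Since $N_v$ commutes with $v*t$,
$$(v*t)z-z=\sum_g\lambda_g\,\pi(g)\Delta_t .$$
In any orthogonal representation, the closed convex hull of the orbit of a vector contains its projection onto the invariant vectors. Indeed, the point of least norm in the hull is invariant, and all points of the hull have the same projection. Apply this to the vector $(\Delta_t)_{t\in T}$ in the sum of $|T|$ copies of $\pi|_{N_v}$. Together with (8), it gives
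$$\inf_{z\in Z}\max_{t\in T}\|(v*t)z-z\|^2\le\max_{t\in T}\|t\bullet y-y\|^2\le C_T\sum_{s\in S}\|s\bullet y-y\|^2,$$
where $C_T=\max_{t\in T}\ell(t)^2$. Take the infimum over $y$ and use (7). ∎

**Proof of Theorem C.** The group $G$ is infinite and $K_{[u]}$ has finite index, so $K\ne1$. Choose $f\in K$ and a word $w$ with $f(w)\ne w$. For $h\in K$, the commutator $[w*h,f]$ lies in $K'$, fixes $w$, and has section $h$ at $w$. Therefore
$$(K')_{[wu]}\supseteq K_{[u]}.$$
Choose finitely many generators $h_1,\dots,h_m$ of the finite-index subgroup $K_{[u]}$. Choose $t_i\in K'$ that fix $wu$ and satisfy $t_i|_{wu}=h_i$.

Suppose that $G$ is amenable, and take $Z$ and $\kappa$ from Proposition 1. For $v\in X^n$, the element $v*t_i$ fixes $vwu$ and has section $h_i$ there. With $T=\{t_1,\dots,t_m\}$, the two propositions give
$$0<\kappa^2\le C_T\Lambda^{-n}E(Z)\qquad\text{for all }n.$$
This is impossible, since $\Lambda>1$. ∎

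## 5. The Hanoi Towers groups

For a set $I$ of pegs, the subgroup $\langle a_{ij}:i,j\in I\rangle$ acts on a word through its subsequence of letters from $I$. This subgroup is therefore isomorphic to $H^{(|I|)}$. In particular, it suffices to prove non-amenability for $H=H^{(4)}$.

The group $H$ is self-replicating. It is transitive on letters, and for $i,j\ne0$ the generator $a_{ij}$ fixes $0$ with section $a_{ij}$. For $l\neq0,j$, the element $a_{0l}a_{0j}a_{0l}$ fixes $0$ with section $a_{0j}$.

**Lemma 3.** *$H$ satisfies (b) with $\Lambda=4/3$.*

*Proof.* Let $y=(y_0,\dots,y_3)\in Y^X$ have mean $\bar y$, and put $V=\sum_x\|y_x-\bar y\|^2$. For $s=a_{ij}$, let $p,q$ be the other two pegs, and put
$$m_s=\tfrac12(y_p+y_q),\qquad \beta_s=\|sm_s-m_s\|,\qquad \gamma_s=\|m_s-\bar y\|.$$
By (2) and convexity,
$$\|sy-y\|^2=2\|y_i-y_j\|^2+\|sy_p-y_p\|^2+\|sy_q-y_q\|^2\ge2\|y_i-y_j\|^2+2\beta_s^2 .$$
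Expanding squares gives $\sum_{i<j}\|y_i-y_j\|^2=4V$ and $\sum_s\gamma_s^2=V/2$. Hence
$$\mathcal E(y)\ge\sum_s(2\beta_s^2+16\gamma_s^2).$$
By the triangle and Cauchy–Schwarz inequalities,
$$\|s\bar y-\bar y\|^2\le(\beta_s+2\gamma_s)^2\le\big(\tfrac12+\tfrac14\big)(2\beta_s^2+16\gamma_s^2).$$
Summing over $s$ gives $E(Y)\le\mathcal E(\bar y)\le\frac34\mathcal E(y)$. ∎

On $k$ pegs the same computation gives the constant $k(k-2)/(k+2)$. For the amenable group $H^{(3)}$ this is $3/5$, the conductance scaling factor of the Sierpiński gasket.

**Lemma 4.** *$H$ satisfies (a) with $K=H''$ and $u=0$.*

*Proof.* For distinct letters $x,y$, let $M_{xy}$ be the group of sections $g|_x$, where $g\in H'$ fixes all letters and has support in $\{x,y\}$. Conjugation by $f\in H$ gives
$$M_{f(x)f(y)}=f|_x\,M_{xy}\,(f|_x)^{-1}.\tag{9}$$
Taking $f=a_{xy}$ gives $M_{yx}=M_{xy}$. Taking $f=a_{xx'}$ with $x'\ne x,y$ gives $M_{x'y}=M_{xy}$. So all the $M_{xy}$ equal one group $M$. By (9), $M$ is normal in $H$.

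We claim that $M\supseteq H'$. Put $a=a_{01}$, $b=a_{02}$, $c=a_{12}$. Direct computation gives
$$acab=(a,\ cb,\ a,\ acab),\qquad (acab)^2=(1,\ [c,b],\ 1,\ (acab)^2).$$
Squares lie in $H'$, because $H$ is generated by involutions. Hence $[c,b]\in M_{13}=M$. By relabelling the pegs, $M$ contains the commutator of any two generators that share a peg. Generators with no common peg commute. Since $M$ is normal, the claim follows.

Now let $h,\tilde h\in H'$, and let $x,y,\tilde y$ be distinct letters. Choose $g,\tilde g\in H'$ with supports in $\{x,y\}$ and $\{x,\tilde y\}$ and with sections $h,\tilde h$ at $x$. Then $[g,\tilde g]=x*[h,\tilde h]$. This proves $x*H''\le H''$.

Finally, $H'$ induces $\mathrm{Alt}(4)$ on the letters, so some $f\in H'$ induces $(02)(13)$. Given $h\in H'$, choose $g\in H'$ with support in $\{0,1\}$ and $g|_0=h$. Then $[g,f]\in H''$ fixes $0$ and has section $h$ there. So $(H'')_{[0]}$ contains $H'$, which has index at most $2^6$. ∎

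By Theorem C, the group $H^{(k)}$ is non-amenable for all $k\ge4$. The next proposition completes the proof of Theorem A.

**Proposition 5.** *No group $H^{(k)}$ contains a non-abelian free subgroup.*

*Proof.* We use Nekrashevych's alternative [N1, Theorem 3.3]. Suppose a group acts faithfully on a locally finite rooted tree and contains a non-abelian free subgroup. Then at least one of the following holds:

1. some non-abelian free subgroup has trivial stabilizer at some boundary point;
2. the group of germs at some boundary point contains a non-abelian free subgroup.

Here the group of germs is the stabilizer of the point, modulo the elements acting trivially near it. We exclude both cases by induction on $k$, starting from $H^{(2)}=\mathbb Z/2$.

*Case 1.* We show that all boundary orbits have subexponential growth, using a halving argument in the style of Szegedy [Sz]. Regard an infinite word as a configuration of infinitely many disks. Let $m_k(r)$ be the largest number of distinct disks moved by at most $r$ legal moves on $k$ pegs, from any configuration. Clearly $m_2(r)\le1$. We claim that
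$$m_k(2r)\le m_k(r)+1+2m_{k-1}(r).$$

Split a sequence of at most $2r$ moves into two halves of at most $r$ moves each. Call the $m_k(r)+1$ smallest moved disks *small*, and the other moved disks *large*. (If fewer disks move, the bound is clear.) In each half, some small disk stays in place, and no large disk can enter or leave its peg. The moves of large disks in that half therefore form a legal sequence on $k-1$ pegs. This proves the claim.

It follows that $m_k(r)=O((\log r)^{k-2})$. In $r$ moves, only the top $m_k(r)$ disks of each initial stack can move. So at most $k^{k\,m_k(r)}$ configurations can be reached. This is subexponential in $r$, which excludes case 1.

*Case 2.* Let $g,h$ fix the boundary point $x_1x_2\ldots$, and represent them by words in the generators. Taking the section at a letter $x$ deletes some generators from a word and keeps the others. If any generator in the word involves peg $x$, the rightmost such generator is deleted.

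The lengths of the words representing $g|_{x_1\dots x_n}$ and $h|_{x_1\dots x_n}$ are eventually constant. So for large $n$ neither word involves peg $x_{n+1}$. The two sections then lie in one copy of $H^{(k-1)}$, and by induction they satisfy a non-trivial relation. The germs of $g$ and $h$ satisfy the same relation. ∎

## 6. Contracting groups

### 6.1. Groups generated by two finite subgroups

For a finite group $F$ acting on $Y$, let $\rho_F(y)$ be the distance from $y$ to the affine subspace $\operatorname{Fix}F$. The nearest fixed point is the mean of the orbit, so
$$\sum_{f\in F}\|fy-y\|^2=2|F|\,\rho_F(y)^2.$$
Suppose that $S=(A\cup B)\setminus\{1\}$, where $A,B$ are finite subgroups with trivial intersection. Let $D(Y)$ be the distance between $\operatorname{Fix}A$ and $\operatorname{Fix}B$. For $\lambda,\mu>0$,
$$\inf_y\big(\lambda\rho_A(y)^2+\mu\rho_B(y)^2\big)=\frac{\lambda\mu}{\lambda+\mu}\,D(Y)^2 .\tag{10}$$
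The lower bound follows from $\rho_A+\rho_B\ge D(Y)$. The upper bound follows by taking $y$ on a nearly shortest segment between the two fixed sets.

In particular, $E(Y)$ is a fixed positive multiple of $D(Y)^2$. So (b) is equivalent to
$$D(Y^X)^2\ge\Lambda\, D(Y)^2 .$$

### 6.2. Proof of Theorem B(1) and B(2)

Let $X=\{0,\dots,5\}$, and let $A=\mathrm{Alt}(X)$ act on the first letter. Fix $q\ge1$. For $i\in\mathbb Z/q$ and $a\in A$ define
$$b_i(a)=\begin{cases}(b_{i+1}(a),\,b_{i+1}(a),\,a,\,a,\,a,\,1),& i=0,\\ (b_{i+1}(a),\,b_{i+1}(a),\,a,\,a,\,1,\,1),& i\ne0.\end{cases}$$
These recursions are variants of a construction of P. M. Neumann [Ne]. Put $B_i=\{b_i(a):a\in A\}\cong A$ and $G_i=\langle A,B_i\rangle$. Then $G_0$ is an automaton group over the alphabet $X^q$. For $q=1$ it is the group in Theorem B(1).

**Contraction.** A shortest word in $A\cup B_i$ alternates between the two subgroups, and elements of $A$ have trivial first-level sections. So an element of length $r$ has first-level sections of length at most $(r+1)/2$. Hence $G_0$ is contracting. Its nucleus is $\mathcal N=A\cup B_0$, since each of these elements occurs as an arbitrarily deep section of an element of $B_0$.

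**Condition (a).** The tuple defining $b_i(a)$ has repeated entries. Every rearrangement of it is therefore obtained by conjugating with an even permutation, and lies in $G_i$.

Let $s\in A\cup B_{i+1}$ and $x\neq y$. Take two rearrangements that differ by exchanging an entry $s$ at $x$ with an entry $1$ at $y$. Their quotient has section $s$ at $x$ and support in $\{x,y\}$. By taking products, every $h\in G_{i+1}$ is the section at $x$ of an element of $G_i$ with support in $\{x,y\}$.

Taking commutators as in Lemma 4 gives $x*G_{i+1}'\le G_i$. The group $G_{i+1}$ is perfect, since it is generated by perfect groups. Thus $G_i=G_{i+1}^X\rtimes A$. Iterating $q$ times shows that $G_0$ is self-replicating over $X^q$ and satisfies (a) with $K=G_0$.

**Condition (b).** If $Y$ is a Hilbert $G_{i+1}$-space, then (2) makes $Y^X$ a Hilbert $G_i$-space. In $Y^X$, the set $\operatorname{Fix}A$ is the diagonal, and
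$$\operatorname{Fix}B_i=(\operatorname{Fix}B_{i+1})^2\times(\operatorname{Fix}A)^{r_i}\times Y^{4-r_i},$$
where $r_0=3$ and $r_i=2$ otherwise. By (10),
$$D(Y^X)^2=\inf_{y\in Y}\big(2\rho_{B_{i+1}}(y)^2+r_i\rho_A(y)^2\big)=\frac{2r_i}{2+r_i}\,D(Y)^2 .$$
The product of these factors over one period is $6/5$. So $G_0$ satisfies (b) over $X^q$, and Theorem C shows that it is not amenable. This proves B(1).

**Conformal dimension.** We use the following theorem of Nekrashevych [N2, Theorem 1.3]. For a contracting group with nucleus $\mathcal N$, consider the graph on level $n$ with an arrow $(s,v)$ from $v$ to $s(v)$, labelled $s|_v$, for each $s\in\mathcal N$. A directed path is *essential* if the product of its labels is not in $\mathcal N$. Let $M_p(n)$ be the infimum of $\sum_e\phi(e)^p$ over non-negative functions $\phi$ on arrows whose sum along every essential path is at least 1. Then the Ahlfors-regular conformal dimension of the limit space equals
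$$\inf\{p:\ \lim_n M_p(n)^{1/(np)}<1\}.$$

Let $\Gamma_{i,N}$ be the analogous graph on $X^N$ with arrows from $A\cup B_i$. Call a vertex $x_0\dots x_{N-1}$ *live* if, for every $j$, the group $B_{i+j}$ has non-trivial sections at $x_j$. In any path we discard the arrows with $s=1$. A *switch* is then a passage from an $A$-arrow to a $B_i$-arrow, or conversely.

*Claim.* A path in $\Gamma_{i,N}$ whose product of labels is not in $A\cup B_{i+N}$ makes at least $2^N$ switches at live vertices.

For $N=0$ this is clear. For $N\geq1$, the map $(s,xv)\mapsto(s|_x,v)$ sends the path to a path in $\Gamma_{i+1,N-1}$ with the same product of labels. Consider a switch of the image path at a live vertex $v$. Its two arrows come from $B_i$-arrows, the first ending at a live vertex $xv$ and the second starting at a live vertex $x'v$. We have $x\ne x'$, because their first-level sections have different types.

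Between these two arrows lies a non-empty subpath whose arrows all become trivial in the image. Its first arrow starts at $xv$ and its last arrow ends at $x'v$. Both must be $A$-arrows, since a $B_i$-arrow at a live vertex survives in the image. So the original path switches at $xv$ and at $x'v$. Distinct switches of the image give disjoint pairs of switches, and the claim follows by induction.

Level $n$ over the alphabet $X^q$ is the graph $\Gamma_{0,qn}$, which has $(5\cdot4^{q-1})^n$ live vertices. Put $\phi=2^{-qn}$ on arrows starting at live vertices and $\phi=0$ elsewhere. By the claim, $\phi$ has sum at least 1 along every essential path. Hence
$$M_p(n)\le|\mathcal N|\,\big(5\cdot4^{q-1}\,2^{-qp}\big)^n .$$
The conformal dimension is therefore at most $2+q^{-1}\log_2(5/4)$. Taking $q$ large proves B(2). ∎

### 6.3. Proof of Theorem B(3)

Let $X=A=\mathbb F_2^{20}$, with standard basis $e_1,\dots,e_{20}$, and let $A$ translate the first letter. Choose a set $W$ of 63 vectors of even weight such that no four distinct elements of $W$ sum to zero. A greedy choice works, because each step excludes fewer than $63^3<2^{19}$ vectors.

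Define an automorphism $b$ that fixes all letters and has support $W$. On $W$, let its sections take each of the 21 values $b,e_1,\dots,e_{20}$ exactly three times. Then $b^2=1$. Put $B=\langle b\rangle$ and $G=\langle A,B\rangle$.

The group $G$ is contracting by the argument of §6.2. It is self-replicating, because each of $b,e_1,\dots,e_{20}$ is the section at $0$ of a conjugate of $b$ by a translation.

**Condition (a).** Let $K=[G',G]$. The quotient $G/K$ is nilpotent and generated by finitely many involutions, so it is finite. The group $K$ is normally generated by the elements $[[s_1,s_2],s_3]$ with $s_i\in\{b,e_1,\dots,e_{20}\}$.

Choose distinct $w_1,w_2,w_3\in W$ with $b|_{w_i}=s_i$. Let $g_i$ be the conjugate of $b$ by the translation $w_i$. It has support $W+w_i$ and section $s_i$ at $0$.

The three supports meet only in $0$. Indeed, if $x\neq0$ lay in all of them, then two of the three pairs $\{w_i,w_i+x\}\subset W$ would be disjoint. These would give four distinct elements of $W$ with sum zero. Hence
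$$[[g_1,g_2],g_3]=0*[[s_1,s_2],s_3].$$
Conjugating and using self-replication gives $x*K\le K$ for every $x$.

**Condition (b).** Take a fixed point of $A$ as origin in $Y$. The projections onto the subspaces $\operatorname{Fix}\langle e_i\rangle$ commute, so $\sum_i\rho_{\langle e_i\rangle}^2\ge\rho_A^2$. As in §6.2,
$$D(Y^X)^2=\inf_y\Big(3\rho_B(y)^2+3\sum_i\rho_{\langle e_i\rangle}(y)^2\Big)\ge\tfrac32\,D(Y)^2 .$$
By Theorem C, $G$ is not amenable.

**Torsion.** Every element is conjugate either to an element of $A\cup B$, which has order at most 2, or to a word
$$g=a_nb\cdots a_1b,\qquad n\ge1,\quad a_j\in A\setminus\{0\}.$$
Give this word complexity $2n+1$ if all the $a_j$ have even weight, and $2n$ otherwise. We show by induction on complexity that $g$ has 2-power order.

The element $g^2$ fixes all letters, so it suffices to treat its sections. Its section at $x$ is
$$b|_{x_{2n}}\cdots b|_{x_1},\qquad x_1=x,\quad x_{j+1}=x_j+a_j,$$
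where the indices of the $a_j$ are read modulo $n$. Reduce this word cyclically in the free product $A*B$. The result is either an element of $A\cup B$, or a word of the above form with $n'\le n$ occurrences of $b$.

If $n'<n$, the complexity has dropped. If $n'=n$, the $2n$ sections alternate between $b$ and basis vectors. Then all $x_j$ lie in $W$, so all $a_j$ have even weight, while the new $A$-letters have odd weight. The complexity has dropped in this case too. So every section of $g^2$ has 2-power order, and therefore so does $g$. ∎

Our results do not decide amenability for contracting groups of conformal dimension exactly 2, or for automata of polynomial activity of degree at least 3.
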